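\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}

\begin{document}

\title{The return times theorem for multiple recurrence and its pointwise characteristic factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Bourgain's return times theorem to multiple recurrence averages of every length. Let $(X,\mu,T)$ be an ergodic system and let $f\in L^\infty(\mu)$. We show that there is a single set of full measure of points $x$ such that, for every other system $(Y,\nu,S)$, all distinct nonzero integers $a_1,\dots,a_k$ and all $g_1,\dots,g_k\in L^\infty(\nu)$, the averages
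\[ \frac1N\sum_{n=1}^N f(T^nx)\,g_1(S^{a_1n}y)\cdots g_k(S^{a_kn}y) \]
converge for $\nu$-a.e.\ $y$. The Host--Kra--Ziegler factors $\cZ_k$ are pointwise characteristic in both systems. The case $f=1$ is the almost everywhere convergence of Furstenberg's averages, which we do not assume. We also extend the uniform Wiener--Wintner double recurrence theorem and the double return times theorem to any number of functions.
\end{abstract}

\maketitle

\section{Historical Background}

By a \emph{system} we mean an invertible measure preserving transformation of a standard probability space. A bounded sequence $(c_n)$ is a \emph{good weight for the pointwise ergodic theorem} if $\frac1N\sum_{n=1}^Nc_n\,g(S^ny)$ converges almost everywhere for every system $(Y,\nu,S)$ and every $g\in L^\infty(\nu)$. Around 1990, Bourgain strengthened Birkhoff's theorem in two directions.

\begin{theorem}[Return times \cite{BFKO}]
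Let $(X,\mu,T)$ be a system and $f\in L^\infty(\mu)$. For $\mu$-a.e.\ $x$, the sequence $f(T^nx)$ is a good weight for the pointwise ergodic theorem.
\end{theorem}

\begin{theorem}[Double recurrence \cite{BDR}]
Let $(Y,\nu,S)$ be a system, $g_1,g_2\in L^\infty(\nu)$ and $a,b\in\ZZ$. Then $\frac1N\sum_{n=1}^Ng_1(S^{an}y)g_2(S^{bn}y)$ converges for $\nu$-a.e.\ $y$.
\end{theorem}

Rudolph \cite{Rudolph} extended the first theorem to several successive systems. Assani \cite{A00} began the study of averages that mix return times with multiple recurrence; see also the survey \cite{AP}. There are two ways to order the quantifiers in such a statement.

In the first, the multiple recurrence sequence is the weight. Assani, Duncan and Moore proved the following.

\begin{theorem}[Wiener--Wintner double recurrence \cite{ADM}]\label{ADM}
Let $(Y,\nu,S)$ be ergodic, let $g_1,g_2\in L^\infty(\nu)$, and let $a,b$ be distinct nonzero integers. For $\nu$-a.e.\ $y$, the averages
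\[ \frac1N\sum_{n=1}^Ng_1(S^{an}y)g_2(S^{bn}y)e^{2\pi in\theta} \]
converge for all $\theta\in\RR$. If $g_1$ or $g_2$ is orthogonal to the Conze--Lesigne factor, they tend to $0$ uniformly in $\theta$.
\end{theorem}

Zorin-Kranich \cite{ZK} then showed that $g_1(S^{an}y)g_2(S^{bn}y)$ is almost surely a good weight for the pointwise ergodic theorem. Both proofs take the double recurrence theorem as an input, which limits them to two functions.

In the second ordering, the weight is $f(T^nx)$, and the multiple recurrence takes place in a system chosen after $x$. Here the general results concern norm convergence.

\begin{theorem}[Host and Kra \cite{HK09}]\label{HKnorm}
Let $(X,\mu,T)$ be ergodic and $f\in L^\infty(\mu)$. For $\mu$-a.e.\ $x$, for every system $(Y,\nu,S)$ and all $g_1,\dots,g_k\in L^\infty(\nu)$, the averages $\frac1N\sum_{n=1}^Nf(T^nx)\prod_{l=1}^kg_l\circ S^{ln}$ converge in $L^2(\nu)$.
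\end{theorem}

Assani and Moore \cite{AM} obtained the same conclusion for double recurrence weights. We know of no pointwise version of Theorem \ref{HKnorm} for general systems, even for $k=2$. Fornal and Krause \cite{FoK} treat double recurrence with arithmetic weights, including the primes. On the other hand, a weight whose Gowers norms all tend to zero need not be pointwise good even for $k=1$; see \cite{BPK}.

For $k\ge3$, the case $f=1$ is already a well-known problem, listed as open in the survey \cite{Kuca}. It has been settled for K-systems \cite{DL}, for certain weakly mixing systems \cite{A98}, for distal systems \cite{HSY}, and, in a recent preprint, for mixing systems \cite{OAI}.

\section{Introduction}

We prove the pointwise version of Theorem \ref{HKnorm} for all systems and all $k$. The relevant factors are those of Host and Kra \cite{HK05} and Ziegler \cite{Ziegler}.

\begin{mydef}
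Let $(X,\mu,T)$ be ergodic. For real $f\in L^\infty(\mu)$, put $\hk f_1=|\int f\,d\mu|$ and
\[ \hk f_{k+1}^{2^{k+1}}=\lim_{H\to\infty}\frac1H\sum_{h=1}^H\hk{f\cdot f\circ T^h}_k^{2^k}. \]
The factor $\cZ_k=\cZ_k(T)$ is characterized by the property that $f\in\cZ_k^\perp$ if and only if $\hk f_{k+1}=0$.
\end{mydef}

We strengthen the results above in three ways.
\begin{itemize}
\item In Theorem \ref{HKnorm}, norm convergence is replaced by almost everywhere convergence, and the exceptional set in $X$ still depends only on $f$.
\item The factor $\cZ_k$ is shown to be pointwise characteristic in both systems.
\item Theorem \ref{ADM} and the theorem of Zorin-Kranich are extended from two functions to $k$ functions.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
Let $(X,\mu,T)$ be an ergodic system and $f\in L^\infty(\mu)$. There is a set $X_f\subset X$ of full measure with the following property. Let $x\in X_f$, let $k\ge2$, let $a_1,\dots,a_k$ be distinct nonzero integers, let $(Y,\nu,S)$ be any system, and let $g_1,\dots,g_k\in L^\infty(\nu)$. Put
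\[ \mathcal A_N(x,y)=\frac1N\sum_{n=1}^Nf(T^nx)\prod_{l=1}^kg_l(S^{a_ln}y). \]
\begin{enumerate}
\item (Pointwise characteristic factors) Suppose that $S$ is ergodic, and that $f\in\cZ_k(T)^\perp$ or some $g_l\in\cZ_k(S)^\perp$. Then $\mathcal A_N(x,y)\to0$ for $\nu$-a.e.\ $y$.
\item (Return times theorem for multiple recurrence) In all cases, $\mathcal A_N(x,y)$ converges for $\nu$-a.e.\ $y$.
\end{enumerate}
\end{theorem}

For the other ordering of the quantifiers we obtain the following.

\begin{theorem}\label{WW}
Let $(Y,\nu,S)$ be ergodic, let $k$, $a_l$ and $g_l$ be as above, and put $c_n(y)=\prod_{l=1}^kg_l(S^{a_ln}y)$.
\begin{enumerate}
\item (Uniform Wiener--Wintner theorem) If some $g_l\in\cZ_k^\perp$, then for $\nu$-a.e.\ $y$,
\[ \lim_{N\to\infty}\sup_{\theta\in\RR}\Big|\frac1N\sum_{n=1}^Nc_n(y)e^{2\pi in\theta}\Big|=0. \]
\item (Universal weights) For $\nu$-a.e.\ $y$, the sequence $c_n(y)$ is a good weight for the pointwise ergodic theorem. In particular, $\frac1N\sum_{n=1}^Nc_n(y)e^{2\pi in\theta}$ converges for all $\theta$.
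\end{enumerate}
\end{theorem}

To pass from norm estimates to pointwise ones, we must control an average whose length depends arbitrarily on the point. A chaining argument reduces this to differences of two averages, where each length is used on a set of local density at most $\eta$. The main step, Proposition \ref{mainprop}, bounds such differences by a power of $\eta$. It allows both the functions $g_l$ and the lengths to depend arbitrarily on $x$, and this is what makes $X_f$ universal. Convergence in the product system would not suffice, since its null set depends on $Y$ and the $g_l$.

Several ingredients are borrowed. The lift to a higher dimensional box and the elimination of functions through their dual functions come from the norm convergence proofs of Tao \cite{Tao} and Walsh \cite{Walsh}. The chaining is of Rademacher--Menshov type, and the transference is Calder\'on's. The count on a grid in Lemma \ref{cross} is modelled on lower bounds for simultaneous message protocols \cite{BGKL} and locally decodable codes \cite{KT}. The deduction of Theorem \ref{WW} follows \cite{ADM} and \cite{ZK}.

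Section \ref{sec:lemmas} lists elementary lemmas. Sections \ref{sec:cross} and \ref{sec:est} prove the main estimate. Parts (1) and (2) of Theorem \ref{main} are proved in Sections \ref{sec:perp} and \ref{sec:nil}, and Theorem \ref{WW} in Section \ref{sec:WW}.

By multilinearity, we may take $f$ and the $g_l$ real and bounded by $1$. We write $[N]=\{0,\dots,N-1\}$. Dyadic intervals and cubes are subsets of $\ZZ$ and $\ZZ^d$, and $I_t(j)$ is the dyadic interval of length $t$ containing $j$. Implied constants may depend on $k$. Outside Sections \ref{sec:cross} and \ref{sec:est} they may also depend on the $a_l$ and on the cutoff $\varphi$ introduced below.

\section{Some Lemmas}\label{sec:lemmas}

The three lemmas of this section are proved in the appendix. The first is the chaining argument.

\begin{mydef}\label{thin}
Let $M$ be a power of $2$. An \emph{$\eta$-thin family} on $[M]$ is a set $E\subset[M]$, together with powers of two $t_2(j)<t_1(j)\le M$ for $j\in E$, such that
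\begin{enumerate}
\item[(a)] every dyadic interval $I$ contains at most $\eta|I|$ points $j\in E$ with $t_2(j)\le|I|\le t_1(j)$;
\item[(b)] the distinct intervals $I_{t_i(j)}(j)$, for $j\in E$ and $i=1,2$, have total length at most $12M/\eta$.
\end{enumerate}
\end{mydef}

\begin{lemma}\label{chain}
Let $\tau:[M]\to\{1,2,4,\dots,M\}$. There are functions $\tau_0\ge\tau_1\ge\dots\ge\tau$ with values in the same set, equal to $\tau$ from some index on, such that for every $r\ge0$:
\begin{enumerate}
\item the distinct intervals $I_{\tau_r(j)}(j)$ have total length at most $2^{r+1}M$;
\item the set $\{\tau_{r+1}<\tau_r\}$, with $t_1=\tau_r$ and $t_2=\tau_{r+1}$, is a $2^{1-r}$-thin family.
\end{enumerate}
\end{lemma}

The second lemma is a form of rejection sampling. We write $\|\cdot\|$ for total variation.

\begin{lemma}\label{sample}
Let $\sigma\neq0$ be a positive measure on a finite set, and let $(\gamma_\zeta)_\zeta$ be a finite family of signed measures with $\|\gamma_\zeta\|\le1$ and $|\gamma_\zeta|\le\sigma$. There are random functions $\zeta\mapsto\xi(\zeta)\in\operatorname{supp}\sigma$ and $\zeta\mapsto b(\zeta)\in[-1,1]$ such that $\xi(\cdot)$ always takes at most $\|\sigma\|+2$ values, and
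\[ \int F\,d\gamma_\zeta=2\,\EE\big[b(\zeta)F(\xi(\zeta))\big]\qquad\text{for all $F$ and $\zeta$.} \]
\end{lemma}

Let $\varphi:\RR\to\RR$ be Lipschitz and supported in $[0,1]$. For $t$ a power of $2$, put $\varphi_t(n)=\int_{(n-1)/t}^{n/t}\varphi$. This kernel is supported in $1\le n\le t$, is $O(1/t)$, has Lipschitz constant $O(1/t^2)$, and has a sum independent of $t$. For fixed $x$, define
\begin{equation}\label{At}
A_t(y)=\sum_n\varphi_t(n)f(T^nx)\prod_{l=1}^kg_l(S^{a_ln}y),\qquad U_t(y)=\frac1t\sum_{|j|<t}|A_t(S^jy)|.
\end{equation}
Call $x$ \emph{generic for $f$} if, for every finite product $F$ of functions $f\circ T^h$, the forward and backward Birkhoff averages of $F$ at $x$ tend to $\int F\,d\mu$. In an ergodic system almost every point is generic for $f$. The third lemma is a generalized von Neumann inequality.

\begin{lemma}\label{vN}
Let $T$ and $S$ be ergodic, let $x$ be generic for $f$, and let $y$ be generic for each $g_l$. Then
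\[ \limsup_{t\to\infty}U_t(y)\ll\min\big(\hk f_{k+1},\hk{g_1}_{k+1},\dots,\hk{g_k}_{k+1}\big). \]
\end{lemma}

We also use two known estimates for ergodic $S$. They combine Host's results on box seminorms \cite{Host} with the comparison of seminorms along powers in \cite{FK}. First, if $s\ge2$ and $b_1,\dots,b_s$ are nonzero integers, then for any cubes $J\subset\ZZ^s$ with side tending to infinity,
\begin{equation}\label{box}
\lim\frac1{|J|}\sum_{h\in J}\int\prod_{\epsilon\in\{0,1\}^s}g\circ S^{\sum_i\epsilon_ib_ih_i}\,d\nu\le|b_1\cdots b_s|\,\hk g_s^{2^s}.
\end{equation}
Second, for $k\ge2$,
\begin{equation}\label{normest}
\limsup_{N\to\infty}\Big\|\frac1N\sum_{n=1}^N\prod_{l=1}^kg_l\circ S^{a_ln}\Big\|_{L^2(\nu)}\ll\min_l\hk{g_l}_k.
\end{equation}

\section{A Crossing Lemma}\label{sec:cross}

Fix $k\ge2$ and a power of two $N$, and let $\Omega=[N]^{k+2}$. We write its points as
\[ z=(z_0,z_1,\dots,z_k),\qquad z_0=(v,\omega)\in[N]^2,\quad z_1,\dots,z_k\in[N]. \]
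In the application, $v$ is the position along the orbit of $x$. For $B\subset\{0,\dots,k\}$ put $z_{\hat B}=(z_l)_{l\notin B}$, and write $z_{\hat m}$ when $B=\{m\}$.

A \emph{slice} $Q$ is a nonempty intersection of a dyadic cube of $\Omega$ with a hyperplane $v=\text{const}$. We denote that cube by $Q^*$ and its side by $\ell(Q)$. Two slices that meet are nested. A \emph{line} of $Q$ is obtained by fixing all but one of $\omega,z_1,\dots,z_k$.

Fix a direction $m\in\{0,\dots,k\}$.
\begin{itemize}
\item If $m\ge1$, a \emph{cell} is a slice, and we put $Q^\sharp=Q$ and $d=1$.
\item If $m=0$, a \emph{cell} is a dyadic cube, and we put $Q^\sharp=Q^*$ and $d=2$.
\end{itemize}
The \emph{fiber} of a cell $P$ through $z\in P$ is $\{q\in P:q_{\hat m}=z_{\hat m}\}$. We identify it with a dyadic cube of $V=[N]^d$, the range of $z_m$.

By the maximal inequality, the density of a fixed set rarely rises sharply when one passes from a fiber to a smaller one. The next lemma says that this remains true when the set is selected by short labels, provided that each label ignores one coordinate and the scales of the rise are spread out along lines.

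\begin{lemma}\label{cross}
There is $C_1=C_1(k)$ such that the following holds for every integer $L\ge2$. Let $\alpha=(\alpha_l)_{l\notin\{0,m\}}$, where each $\alpha_l$ is a function on $\Omega$ with at most $2^L$ values. Let a set $Z_a\subset\Omega$ be given for each value $a$ of $\alpha$. Let $F\subset\Omega$, and suppose that for $z\in F$ there are slices $z\in Q^-(z)\subset Q^+(z)$ such that:
\begin{enumerate}
\item on $Q^+(z)$, each $\alpha_l$ is independent of the coordinate $z_l$;
\item for every slice $Q$, the set $\{z\in F:Q^-(z)\subset Q\subset Q^+(z)\}$ has density at most $L^{-C_1}$ on every line of $Q$;
\item the set $Z_{\alpha(z)}$ has density at most $L^{-C_1}$ on the fiber of $Q^+(z)^\sharp$ through $z$, and at least $1/L$ on the fiber of $Q^-(z)^\sharp$ through $z$.
\end{enumerate}
Then $|F|\le|\Omega|/L$.
\end{lemma}

The idea is that a grid of side $s$ in $\kappa$ dimensions carries only $\kappa s^{\kappa-1}$ labels but has $s^\kappa$ points. If many points required a rise at their own scales, there would be too few choices of labels to pay for them.

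\begin{proof}
Put $\epsilon=1/L$, $s=80kL^2$ and $\rho=L^{1-C_1}$. Choose $C_1$ so that $s^{2k}\rho\le1/16$ for all $L\ge2$. Suppose that $F$ has density greater than $\epsilon$. If $m\ge1$, fix a value of $z_0$ for which this remains true. In both cases we can then write points as $z=(\xi,\zeta)$, with $\xi=z_m\in V$ and $\zeta\in[N]^\kappa$. Here $\kappa\in\{k-1,k\}$ is the number of labels. The \emph{range} of $z\in F$ is the interval $[\ell(Q^-(z)),\ell(Q^+(z))]$.

\emph{Crossings.} Call a dyadic cube of $V$ \emph{light} for $(\zeta,a)$ if $\{\xi:(\xi,\zeta)\in Z_a\}$ has density at most $L^{-C_1}$ in it, and \emph{heavy} if the density is at least $1/L$. The heavy subcubes of a light cube cover at most a fraction $\rho$ of it.

Take $\xi$ uniformly at random, and reveal the dyadic cubes containing it from the largest to the smallest. A \emph{crossing} consists of waiting for a light cube and then for a heavy one. After any stopping time, and for any pair $(\zeta,a)$ determined at that time, the conditional probability of a further crossing is at most $\rho$.

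For $z\in F$, let $t(z)$ be the side of the first cube after the side $\ell(Q^+(z))$ that is heavy for $(\zeta,\alpha(z))$. By (3), it exists and lies in the range of $z$. For some $n=n(z)$, it is the side at which the $n$-th successive crossing for $(\zeta,\alpha(z))$ ends. Put $n_0=(k+2)L$. The points with $n(z)>n_0$ have density at most $2^{kL}\rho^{n_0}\le\epsilon/4$. Let $F'$ be the rest of $F$.

\emph{Anchors.} For $z=(\xi,\zeta)\in F'$, let $\Pi(z)\subset[N]^\kappa$ be the dyadic cube of side $t(z)$ containing $\zeta$, and put
\[ F(z)=\{\zeta'\in\Pi(z):(\xi,\zeta')\in F',\ t(\xi,\zeta')\le t(z)\}. \]
Call $z$ an \emph{anchor} if $|F(z)|\ge\epsilon|\Pi(z)|/4$. For fixed $\xi$, take the maximal cubes among the $\Pi(z)$ with $z$ not an anchor. They are disjoint, and the corresponding sets $F(z)$ cover all the non-anchors. So the non-anchors have density at most $\epsilon/4$, and the anchors have density at least $\epsilon/2$.

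\emph{A random grid.} Choose $u_{l,i}\in[N]$ independently and uniformly, for $l\notin\{0,m\}$ and $i\in[s]$. Given an anchor $z=(\xi,\zeta)$ and $\mathbf i\in[s]^\kappa$, let $\zeta^{\mathbf i}$ be the point of $\Pi(z)$ congruent to $(u_{l,i_l})_l$ modulo $t(z)$. Each $\zeta^{\mathbf i}$ is uniform in $\Pi(z)$. Hence, with probability at least $\epsilon/8$, we have $\zeta^{\mathbf i}\in F(z)$ for at least $J=\lceil\epsilon s^\kappa/8\rceil$ indices.

Fix a power of two $t\le t(z)$, and condition on all but one coordinate of $\zeta^{\mathbf i}$. By (2), the probability that $(\xi,\zeta^{\mathbf i})$ lies in $F$ and has $t$ in its range is at most $L^{-C_1}$. Apply this with $t=t(z)$, and with $t=\ell(Q^-(\xi,\zeta^{\mathbf i'}))$ for each $\mathbf i'\ne\mathbf i$ with $\zeta^{\mathbf i'}\in F(z)$. The latter choice is allowed because some coordinate of $\zeta^{\mathbf i}$ is independent of $\zeta^{\mathbf i'}$. These events have total probability at most $s^{2\kappa}L^{-C_1}\le\epsilon/16$.

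Thus, with probability at least $\epsilon/16$, there are $J$ grid points in $F$ whose ranges are pairwise disjoint and lie below $t(z)$. Fix $\zeta$ and $(u_{l,i})$ so that, for a set of $\xi$ of density at least $\epsilon^2/32$, the point $(\xi,\zeta)$ is an anchor with this property.

\emph{Counting.} For each such $\xi$, record the following data.
\begin{itemize}
\item The pair $(\alpha(z),n(z))$. There are at most $2^{kL}n_0$ possibilities.
\item All labels $\alpha(\xi,\zeta^{\mathbf i})$. Since $\{\xi\}\times\Pi(z)\subset Q^+(z)$, the value $\alpha_l(\xi,\zeta^{\mathbf i})$ does not depend on $i_l$. There are at most $2^{kLs^{\kappa-1}}$ possibilities.
\item The $J$ indices, in decreasing order of their ranges. There are at most $s^{\kappa J}$ possibilities.
\end{itemize}
Once the record is fixed, its first item specifies $t(z)$ as a stopping time. At that time the grid is determined, and $\xi$ must then perform $J$ successive crossings for prescribed pairs. This has probability at most $\rho^J$. Since $s^\kappa\rho\le1/2$ and $J\ge10kLs^{\kappa-1}$, we obtain
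\[ \frac1{32L^2}\le n_0\,2^{kL+kLs^{\kappa-1}-J}\le(k+2)L\,2^{-8kL}, \]
which is false.
\end{proof}

\section{The Main Estimate}\label{sec:est}

Put $\pi(z)=v+z_1+\dots+z_k$. Let $e_0,e_1,\dots,e_k$ be the unit vectors in the coordinates $v,z_1,\dots,z_k$.

\begin{mydef}
An \emph{$(\eta,L)$-test} is a set $E\subset\Omega$ together with, for each $z\in E$, slices $z\in Q_2(z)\subsetneq Q_1(z)$ and kernels $\psi_{z,1},\psi_{z,2}:\ZZ\to\RR$. Writing $\cQ$ for the set of all these slices, we require the following.
\begin{enumerate}
\item[(T1)] For every slice $Q$, the set $\{z\in E:Q_2(z)\subset Q\subset Q_1(z)\}$ has density at most $\eta$ on every line of $Q$.
\item[(T2)] $\eta\sum_{Q\in\cQ}|Q|\le L|\Omega|$.
\item[(T3)] With $\ell=\ell(Q_i(z))$, the kernel $\psi_{z,i}$ is bounded by $L/\ell$ and is $L/\ell^2$-Lipschitz. If $\psi_{z,i}(n)\ne0$, then $z+ne_m\in Q_i(z)^*$ for $0\le m\le k$.
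\item[(T4)] The kernel $\psi_z=\psi_{z,1}+\psi_{z,2}$ has sum zero.
\end{enumerate}
For $\Phi:\ZZ\times\Omega\to[-1,1]$, put
\[ \cF_E(\Phi)=\frac1{|\Omega|}\sum_{z\in E}\Big|\sum_n\psi_z(n)\,\Phi(\pi(z)+n,z)\Big|. \]
\end{mydef}

A subset of a test is again a test. By (T3), we have $\sum_n|\psi_z(n)|\le2L$.

\begin{mydef}
\emph{Labels} for a test are functions $\alpha_0,\dots,\alpha_k$ on $\Omega$ such that, for every $Q\in\cQ$, the function $\alpha_0$ is independent of $z_0$ on $Q^*$, and each $\alpha_l$ with $l\ge1$ is independent of $z_l$ on $Q$.

Let $l\in B\subset\{0,\dots,k\}$. A function $K:\ZZ\times\Omega\to[-1,1]$ has \emph{type} $(B,l)$ if $K(\cdot,z)=K(\cdot,\tilde z)$ whenever
\[ z_{\hat B}=\tilde z_{\hat B},\qquad\alpha_l(z)=\alpha_l(\tilde z), \]
and, for some $Q\in\cQ$, both points lie in $Q$ (if $0\notin B$) or in $Q^*$ (if $0\in B$). Types are ordered first by $\sum_{i\in B}2^i$ and then by $l$.
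\end{mydef}

A product of functions of one type has that type. Restricting the test or refining the labels preserves types.

\begin{prop}\label{mainprop}
There is $C_0=C_0(k)$ with the following property. Let $L\ge C_0$ be an integer and let $L^{C_0}\le1/\eta\le2^L$. Let $E$ be an $(\eta,L)$-test, with labels taking at most $2^L$ values each. If $\Phi$ is a product of functions each of which has a type, then $\cF_E(\Phi)\le1/L$.
\end{prop}

We remove the least type $(B,m)$ by the Cauchy--Schwarz inequality in the direction $m$. This creates a copy of each remaining function at a second point $z'$. Making $z'_m$ locally constant would cost a factor of about $1/\eta$, which is too much, so we store $z'_m$ in a label. For functions of types $(B,l)$ with $l>m$, doing so would recreate the type being removed. For those functions, Lemma \ref{cross} lets us replace $z'$ by a point $z^+$ whose $m$-th coordinate can be made locally constant at the cost $L^{O(1)}$.

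\begin{proof}
We use descending induction on the least type allowed, increasing $C_0$ at each step. For the empty product, $\cF_E(1)=0$ by (T4). Let $(B,m)$ be the least type allowed, and write
\[ \Phi=KG,\qquad G=K'R. \]
Here $K$ has type $(B,m)$, the product $K'$ collects the types $(B,l)$ with $l>m$, and $R$ collects the types $(B',l)$ with $B'$ later than $B$. Cells and fibers refer to the direction $m$.

\smallskip
\noindent\textbf{Step 1: Splitting the test.} For a cell $P$, put
\[ \chi(P)=\eta\sum_{Q\in\cQ,\ Q^\sharp\supset P}\frac{|Q|}{|Q^\sharp|}. \]
The terms with a given $Q^\sharp$ contribute at most $\eta$, so $\chi$ increases by at most $\eta$ from a cell to its child. By (T2), the mean of $\chi(\{z\})$ is at most $L$.

Let $\delta=L^{-10}$. For $0\le r<L^{14}$, let $\cP_r$ be the family of maximal cells with $\chi\ge r\delta$, and let
\[ E_r=\{z\in E:\ r\delta\le\chi(Q_1(z)^\sharp)\le\chi(Q_2(z)^\sharp)<(r+1)\delta\}. \]
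If $z\in E$ lies in no $E_r$, then either $\chi(\{z\})\ge L^4$, or $Q_2(z)^\sharp\subset P\subset Q_1(z)^\sharp$ for some $r$ and some $P\in\cP_r$. By (T1), applied to the slices of $P$, such points have density at most $L^{-3}+L^{14}\eta$. They contribute $O(L^{-2})$ to $\cF_E(\Phi)$.

\smallskip
\noindent\textbf{Step 2: Dual functions.} Let $\theta(z)$ be the sign of the inner sum in $\cF_E(\Phi)$. Let $p_i(z,\cdot)$ be the uniform probability on the fiber of $Q_i(z)^\sharp$ through $z$. Put $p=p_1+p_2$ and
\begin{align*}
W(z,q)&=\theta(z)\sum_{i=1,2}\ell(Q_i(z))\,\psi_{z,i}(\pi(q)-\pi(z))\,p_i(z,q),\\
D_r(q)&=\sum_{z\in E_r}W(z,q)\,G(\pi(q),z).
\end{align*}
By (T3), we have $|W|\le Lp$, and for any function $\phi$ on $\ZZ$,
\begin{equation}\label{ident}
\sum_qW(z,q)\phi(\pi(q))=\theta(z)\sum_n\psi_z(n)\phi(\pi(z)+n).
\end{equation}
For fixed $Q$ and $q\in Q^\sharp$, the points $z\in Q$ with $z_{\hat m}=q_{\hat m}$ form one line of $Q$. When $m=0$, this line is in the direction $\omega$. Hence (T1) gives
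\begin{equation}\label{mass}
\sum_{z\in E_r}p(z,q)\le\eta\sum_{\substack{Q\in\cQ,\ q\in Q^\sharp\\ r\delta\le\chi(Q^\sharp)<(r+1)\delta}}\frac{|Q|}{|Q^\sharp|}\le\delta+\eta\le2\delta.
\end{equation}
In particular $|D_r|\le2L^{-9}$.

The function $K(u,\cdot)$ is constant on the fibers of each $Q^\sharp$. By \eqref{ident}, the contribution of $E_r$ to $\cF_E(\Phi)$ is therefore the inner product of $D_r$ with $q\mapsto K(\pi(q),q)$, for the uniform probability on $\Omega$. Thus
\[ \cF_E(\Phi)\le O(L^{-2})+\Big\|\sum_rD_r\Big\|_2. \]
The pairs with $|r-r'|\le1$ contribute $O(L^{-4})$ to the square of this norm. So it suffices to prove that
\begin{equation}\label{goal}
|\langle D_r,D_{r'}\rangle|\ll L^{-32}\qquad\text{for }r'\le r-2.
\end{equation}
Indeed, this gives $\cF_E(\Phi)\ll L^{-2}$. We fix such $r$ and $r'$.

\smallskip
\noindent\textbf{Step 3: Domination by coarser slices.} Put
\[ L_1=L^{33},\qquad\beta=\tfrac12L_1^{-C_1},\qquad\Lambda=L_1^{C_1+1}. \]
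We may assume $\eta\le\beta$. The \emph{generation} $\operatorname{gen}(Q)$ of a slice is the number of members of $\cQ$ containing it. For $z\in E$, let $Q^+(z)$ be the largest member of $\cQ$ that contains $Q_1(z)$ and has the same value of $\lfloor\eta\operatorname{gen}/\beta\rfloor$. Let $\cQ^+$ be the set of these slices. Distinct members of $\cQ^+$ containing a given point have distinct values of this integer part. So by (T2),
\begin{equation}\label{pack}
\sum_{Q\in\cQ^+}|Q|\le(1+L/\beta)|\Omega|.
\end{equation}

For any slice $Q$, the points $z\in E$ with $Q_2(z)\subset Q\subset Q^+(z)$ have density at most $2\beta$ on every line of $Q$. Indeed, those with $Q\subset Q_1(z)$ have density at most $\eta$. For the others, $0<\operatorname{gen}(Q_1(z))-\operatorname{gen}(Q)<\beta/\eta$. The members of $\cQ$ of one generation are disjoint, so each generation contributes density at most $\eta$ by (T1).

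Let $p^+(z,\cdot)$ be the uniform probability on the fiber of $Q^+(z)^\sharp$ through $z$. With $\alpha=(\alpha_l)_{l\notin\{0,m\}}$, put
\[ h_a(q)=\sum_{z\in E_{r'},\ \alpha(z)=a}p(z,q),\qquad h_a^+(q)=\sum_{z\in E_{r'},\ \alpha(z)=a}p^+(z,q),\qquad Z_a=\{h_a>\Lambda h_a^+\}. \]
Then
\[ \sum_{z\in E_{r'}}p^+(z,Z_{\alpha(z)})=\sum_a\sum_{q\in Z_a}h_a^+(q)\le2|\Omega|/\Lambda. \]
Hence $p^+(z,Z_{\alpha(z)})\le L_1^{-C_1}$ for all but $2|\Omega|/L_1$ points of $E_{r'}$. By Lemma \ref{cross}, applied with $L_1$, at most $|\Omega|/L_1$ of the remaining points have $p_i(z,Z_{\alpha(z)})\ge1/L_1$ for some $i$. Therefore
\[ \sum_a\sum_{q\in Z_a}h_a(q)=\sum_{z\in E_{r'}}p(z,Z_{\alpha(z)})\le8|\Omega|/L_1. \]
Call $(q,a)$ \emph{good} if $2^{-kL}/L_1\le h_a(q)\le\Lambda h_a^+(q)$. Since $\alpha$ has at most $2^{kL}$ values,
\begin{equation}\label{bad}
\sum_{(q,a)\text{ not good}}h_a(q)\le9|\Omega|/L_1.
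\end{equation}

\smallskip
\noindent\textbf{Step 4: Writing $D_{r'}$ as an average of products.} The function $D_r$ is supported on the cells of $\cP_r$. Fix $P\in\cP_r$. Suppose that $z\in E_{r'}$, that $Q$ is one of $Q_1(z),Q_2(z),Q^+(z)$, and that $Q^\sharp$ meets $P$. Since $\chi(Q^\sharp)<\chi(P)-\delta$, we have
\begin{equation}\label{sep}
Q^\sharp\supset P\qquad\text{and}\qquad\ell(Q)\ge2^{\delta/\eta}\ell(P).
\end{equation}
So for $z\in E_{r'}$ and $q\in P$, the quantities $p(z,q)$, $p^+(z,q)$, $h_a(q)$ and $h_a^+(q)$ depend on $q$ only through $\zeta=q_{\hat m}$.

Define $W_P$ like $W$, but with $\pi(q)$ replaced by its value at a fixed point of $P$. By (T3) and \eqref{sep}, for $z\in E_{r'}$ and $q\in P$ we have $|W_P|\le Lp$ and $|W-W_P|\ll L2^{-\delta/\eta}p$.

Let $\operatorname{pr}Q\subset V$ be the projection of $Q$ to the coordinate $z_m$. Define a measure on $V$ by
\[ \sigma_P=\sum_Q\ell(Q)^{-d}\,1_{\operatorname{pr}Q}, \]
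where $Q$ runs over the distinct slices $Q_i(z)$, $z\in E_{r'}$, with $Q^\sharp\supset P$. Define $\sigma_P^+$ in the same way from the slices $Q^+(z)$. For $z\in E_{r'}$ and $q\in P$, we have $p(z,q)\le\sigma_P(z_m)$ and $p^+(z,q)\le\sigma_P^+(z_m)$.

The term indexed by $Q$ has mass $|Q|/|Q^\sharp|$. Thus \eqref{mass} and \eqref{pack} give
\[ \|\sigma_P\|\le2\delta/\eta\le2^L,\qquad\sum_{P\in\cP_r}\|\sigma_P^+\|\,|P|\le(1+L/\beta)|\Omega|. \]
We \emph{retain} the cells with $\sigma_P\ne0$ and $\|\sigma_P^+\|\le L_1(1+L/\beta)$. On cells failing the first condition, $D_{r'}$ vanishes. Cells failing the second have total density at most $1/L_1$. On a retained cell put
\[ \widetilde D_P(u,\zeta)=\sum_{z\in E_{r'},\ (q,\alpha(z))\text{ good}}W_P(z,q)\,G(u,z)\qquad(q\in P,\ q_{\hat m}=\zeta). \]
Replace $D_{r'}(q)$ by $\widetilde D_P(\pi(q),q_{\hat m})$ on retained cells, and by $0$ elsewhere. By \eqref{bad} and the bounds just given, this changes $\langle D_r,D_{r'}\rangle$ by $O(L^{-32})$. Using \eqref{ident}, we get
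\begin{equation}\label{reduced}
|\langle D_r,D_{r'}\rangle|\le O(L^{-32})+\frac1{|\Omega|}\sum_{P\text{ retained}}\ \sum_{z\in E_r\cap P}\Big|\sum_n\psi_z(n)\,G(\pi(z)+n,z)\,\widetilde D_P(\pi(z)+n,z_{\hat m})\Big|.
\end{equation}

For $\xi^+\in\operatorname{supp}\sigma_P^+$ and $\xi\in V$, write $z^+=(\xi^+,\zeta)$ and $z'=(\xi,\zeta)$. If $z^+,z'\in E_{r'}$ have the same value $a$ of $\alpha$ and $(q,a)$ is good, put
\[ \gamma_{\xi^+,\zeta}(\xi)=\frac{p^+(z^+,q)}{\sigma_P^+(\xi^+)}\cdot\frac{W_P(z',q)}{h_a^+(q)}. \]
Otherwise put $\gamma_{\xi^+,\zeta}(\xi)=0$.

When this coefficient is nonzero, $z^+$ and $z'$ lie in cells $Q^\sharp$ containing $P$, and hence in a common one. They differ only in the coordinate $m\in B$, and their labels $\alpha_l$ agree for $l>m$. Therefore $K'(u,z^+)=K'(u,z')$. The definition of $h_a^+$ now gives
\[ \widetilde D_P(u,\zeta)=\sum_{\xi^+}\sigma_P^+(\xi^+)\,K'(u,z^+)\sum_\xi\gamma_{\xi^+,\zeta}(\xi)\,R(u,z'). \]
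By goodness,
\[ \|\gamma_{\xi^+,\zeta}\|\le L\Lambda,\qquad|\gamma_{\xi^+,\zeta}|\le L\Lambda\cdot2^{kL}L_1\,\sigma_P. \]

Choose $\xi_P^+$ at random with law $\sigma_P^+/\|\sigma_P^+\|$. Then apply Lemma \ref{sample} to the measures $\gamma_{\xi_P^+,\zeta}/(L\Lambda)$. It gives a random function $\xi_P(\zeta)\in\operatorname{supp}\sigma_P$ with $2^{O(L)}$ values. Do this independently in each retained cell. From now on, for $z$ in a retained cell $P$, write
\[ z^+=(\xi_P^+,z_{\hat m}),\qquad z'=(\xi_P(z_{\hat m}),z_{\hat m}),\qquad\Phi'(u,z)=G(u,z)\,K'(u,z^+)\,R(u,z'). \]
Outside the retained cells, set each of the new functions in this product equal to $1$. Since $2L\Lambda\|\sigma_P^+\|\le L^{O(1)}$, inequality \eqref{reduced} yields
\begin{equation}\label{mix}
|\langle D_r,D_{r'}\rangle|\le O(L^{-32})+L^{O(1)}\,\EE\,\cF_{E_r}(\Phi').
\end{equation}

\smallskip
\noindent\textbf{Step 5: The new types.} Number the values of $\xi_P$ in each retained cell, and let $\iota(z)$ be the number of $\xi_P(z_{\hat m})$. Define
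\begin{align*}
\alpha_m'(z)&=\big(\alpha_m(z),\iota(z),\alpha_0(z'),\dots,\alpha_k(z')\big),\\
\alpha_l'(z)&=\big(\alpha_l(z),\alpha_l(z^+)\big)\quad(l>m),\qquad\alpha_l'=\alpha_l\quad(l<m).
\end{align*}
Outside the retained cells, the added entries are a blank symbol. These functions have $2^{O(L)}$ values.

If $\xi$ is in the support of $\sigma_P$ or $\sigma_P^+$, then one slice $Q\in\cQ$ with $Q^\sharp\supset P$ contains $(\xi,z_{\hat m})$ for all $z\in P$. This has two consequences for points $z,\tilde z$ of retained cells.
\begin{enumerate}
\item[(i)] If $z,\tilde z$ lie in the same cell $P$, then $z^+,\tilde z^+$ lie in a common member of $\cQ$. The same holds for $z',\tilde z'$ if also $\iota(z)=\iota(\tilde z)$.
\item[(ii)] If $z,\tilde z\in Q^*$ with $Q\in\cQ$, then $z^+,\tilde z^+,z',\tilde z'$ lie in $Q_0^*$ for a single $Q_0\in\cQ$. Indeed, each of the four points lies in the cube of a member of $\cQ$, and that cube meets $Q^*$. The largest of these cubes and $Q^*$ contains the others.
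\end{enumerate}

Every slice $Q$ of the test $E_r$ has $Q^\sharp$ inside a cell of $\cP_r$. On such a cell, the entries added to $\alpha_m$ do not depend on $z_m$. For $l>m$, the entry $\alpha_l(z^+)$ does not depend on $z_l$, by (i). The label $\alpha_0$ changes only when $m=0$. Thus the $\alpha_l'$ are labels for $E_r$.

The functions in $G(u,z)$ keep their types. The new functions are of three kinds.
\begin{itemize}
\item A function of type $(B,l)$ with $l>m$, evaluated at $z^+$, again has type $(B,l)$. Here $z^+_{\hat B}=z_{\hat B}$, and we use (i) if $0\notin B$ and (ii) if $0\in B$.
\item A function of type $(B',l)$ with $m\in B'$, evaluated at $z'$, has type $(B',m)$, for the same reasons.
\item A function of type $(B',l)$ with $m\notin B'$, evaluated at $z'$, has type $(B'',m)$, where $B''=(B'\setminus\{0\})\cup\{m\}$. For this type we need only compare points $z,\tilde z$ in a common $Q^\sharp$, and hence in a common $P$. If they agree outside $B''$ and have the same $\alpha_m'$, then $z',\tilde z'$ agree outside $B'$ and have the same $\alpha_l$. So (i) applies.
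\end{itemize}
In the last case $\sum_{i\in B''}2^i>\sum_{i\in B'}2^i$. Hence every type in $\Phi'$ is later than $(B,m)$.

Apply the induction hypothesis to $E_r$ and $\Phi'$, with $L$ replaced by $L^{C_2}$ for a large integer $C_2=C_2(k)$. This is permitted once $C_0$ is large enough, and it gives $\cF_{E_r}(\Phi')\le L^{-C_2}$. Now \eqref{mix} implies \eqref{goal}.
\end{proof}

\section{Case when $f$ or some $g_l$ belongs to $\cZ_k^\perp$}\label{sec:perp}

We first turn Proposition \ref{mainprop} into a property of the point $x$ alone. Fix $k$, the $a_l$ and $\varphi$. For $x\in X$, let $\Theta_\eta(x)$ be the supremum of
\begin{equation}\label{theta}
\frac1M\sum_{j\in E}\Big|\sum_n\big(\varphi_{t_1(j)}(n)-\varphi_{t_2(j)}(n)\big)f(T^nx)\prod_{l=1}^kG_l(j+a_ln)\Big|
\end{equation}
over all powers of two $M$, all $\eta$-thin families on $[M]$, and all sequences $G_l:\ZZ\to[-1,1]$.

\begin{theorem}\label{transfer}
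There is $c=c(k)>0$ such that $\int\Theta_\eta\,d\mu\ll\eta^c$.
\end{theorem}

\begin{proof}
We may assume that $\eta$ is small. By monotone convergence, it suffices to treat the supremum over $M\le M_0$, with a bound independent of the power of two $M_0$. We keep the notation $\Theta_\eta$ for it.

Put $A=\max|a_l|$. Only the values of $G_l$ on $[-AM,(A+1)M)$ matter, and by convexity we may take them to be $\pm1$. So there are finitely many candidates, and we choose a maximizer measurably in $x$. Fix a power of two $A'\ge2A+1$. Extend the chosen $E$, $t_i$ and $G_l$ to $\ZZ$ with period $A'M$. Property (a) of Definition \ref{thin} is preserved.

Let $H$ be a power of two comparable to $\eta^{-1/(4C_0)}$. Put $N=A'HM_0$ and $L=H^3$. Fix $x$. At $z\in\Omega$ we use the maximizer chosen for $T^vx$, denoted $(E^v,t_i^v,G_l^v)$, at the position
\[ j(z)=\omega+a_1z_1+\dots+a_kz_k. \]
If $j(z)\in E^v$, write $t_i=t_i^v(j(z))$, and let $Q_i(z)$ be the slice of side $Ht_i$ containing $z$. Put $\psi_{z,1}=\varphi_{t_1}$ and $\psi_{z,2}=-\varphi_{t_2}$. Delete $z$ if, for some $i$, one of $v,z_1,\dots,z_k$ lies in the last $t_i$ places of its dyadic interval of length $Ht_i$. Let $\widetilde E$ be the set of remaining points with $j(z)\in E^v$.

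We claim that $\widetilde E$ is a $(2A\eta,L)$-test. Conditions (T3) and (T4) follow from the deletion and the properties of $\varphi_t$. The map $j$ sends a line of a slice of side $Ht$ injectively into a union of at most $AH+1$ dyadic intervals of length $t$. So (a) gives (T1). Finally, if $Q\in\cQ$ has side $Ht$, then $j(Q)$ lies within $O(Ht)$ of a periodic copy of an interval of length $t$ from (b). For fixed $v$, the position $j(z)$ is uniform modulo the period, and distinct slices of equal side are disjoint. So (b) gives $\sum_{\cQ}|Q|\ll H|\Omega|/\eta$, which implies (T2).

Now put
\[ \Phi(u,z)=f(T^{u-z_1-\dots-z_k}x)\prod_{l=1}^kG_l^v\big(j(z)+a_l(u-\pi(z))\big). \]
The first function does not depend on $z_0$, and the one indexed by $l$ does not depend on $z_l$. With constant labels, they have types $(\{0\},0)$ and $(\{l\},l)$. Proposition \ref{mainprop} gives $\cF_{\widetilde E}(\Phi)\le1/L$.

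We have $\Phi(\pi(z)+n,z)=f(T^nT^vx)\prod_lG_l^v(j(z)+a_ln)$. Before the deletion, the expression $\cF(\Phi)$ therefore equals $\frac1{A'N}\sum_{v\in[N]}\Theta_\eta(T^vx)$.

It remains to estimate the deleted part. Take $x$ with law $\mu$ and $z$ uniform. Given $(v,z_1,\dots,z_k)$, the point $T^vx$ has law $\mu$, and $j(z)$ is uniform modulo the period. Hence $(t_1,t_2)$ is independent of $(v,z_1,\dots,z_k)$, and the probability of deletion is at most $2(k+1)/H$. Thus $\int\Theta_\eta\,d\mu\ll1/L+1/H\ll\eta^{1/(4C_0)}$.
\end{proof}

Fix a countable family of cutoffs $\varphi$ that is dense in $L^1[0,1]$. Let $X_f'$ be the set of points $x$ that are generic for $f$ and satisfy
\begin{equation}\label{summable}
\sum_{r\ge0}\Theta_{2^{1-r}}(x)<\infty
\end{equation}
for all $k$, all $a_1,\dots,a_k$ and all $\varphi$ in the family. By Theorem \ref{transfer}, it has full measure. Its definition involves no second system.

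\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $x\in X_f'$, fix $\varphi$ in the family, and recall \eqref{At}. By Lemma \ref{vN}, $U_t\to0$ almost everywhere. Fix $\epsilon>0$, $r\ge0$ and powers of two $t_0\le M$. Put $U^*=\sup_{t\ge t_0}U_t$.

Given $y$, let $\tau(j)\in[t_0,M]$ be a power of two maximizing $|A_t(S^jy)|$, for $j\in[M]$. Lemma \ref{chain} and \eqref{theta}, with $G_l(j)=g_l(S^jy)$, give
\[ \frac1M\sum_{j\in[M]}|A_{\tau(j)}(S^jy)|\le\frac1M\sum_{j\in[M]}|A_{\tau_r(j)}(S^jy)|+\sum_{r'\ge r}\Theta_{2^{1-r'}}(x). \]
Group the points $j$ with $U^*(S^jy)\le\epsilon$ according to the interval $I=I_{\tau_r(j)}(j)$. For each such interval, $\sum_{j'\in I}|A_{|I|}(S^{j'}y)|\le\epsilon|I|$. By Lemma \ref{chain}(1), these points contribute at most $2^{r+1}\epsilon$ to the first term on the right. Integrating in $y$, we obtain
\[ \int\max_{t_0\le t\le M}|A_t|\,d\nu\le2^{r+1}\epsilon+\|\varphi\|_1\,\nu(U^*>\epsilon)+\sum_{r'\ge r}\Theta_{2^{1-r'}}(x). \]
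Let $M\to\infty$, $t_0\to\infty$, $\epsilon\to0$ and $r\to\infty$, in this order. By \eqref{summable}, $A_t\to0$ almost everywhere.

If $t/2<N\le t$, then $\mathcal A_N(x,y)$ is the average $A_t(y)$ formed with the cutoff $\frac tN1_{[0,N/t]}$. These cutoffs lie in a compact subset of $L^1[0,1]$, and changing the cutoff by $\epsilon$ in $L^1$ changes $A_t$ by at most $\epsilon$. Approximating by finitely many members of the dense family, we conclude that $\mathcal A_N(x,y)\to0$ for a.e.\ $y$.
\end{proof}

\section{Case when $f$ and all $g_l$ belong to $\cZ_k$}\label{sec:nil}

A \emph{nilsequence} is a sequence $F(b^np)$, where $F$ is a continuous function on a compact nilmanifold, $p$ is a point of it, and $b$ is an element of the nilpotent Lie group. Nilsequences are closed under products and under the substitutions $n\mapsto an$. We use two known theorems.

\begin{theorem}[Host and Kra \cite{HK05}]\label{structure}
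The factor $\cZ_k$ of an ergodic system is an inverse limit of $k$-step nilsystems. Consequently, every $\cZ_k$-measurable function bounded by $1$ is an $L^1$ limit of functions bounded by $1$ whose values along almost every orbit form a nilsequence.
\end{theorem}

\begin{theorem}[see Leibman \cite{Leibman}]\label{Leib}
The Ces\`aro averages of a nilsequence converge.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(2)]
For each $k$, put $f_k=\EE(f\mid\cZ_k)$, and choose approximations $f_k^{(i)}\to f_k$ as in Theorem \ref{structure}. Let $X_f$ be the set of $x\in X_f'$ such that, for all $k$ and $i$:
\begin{itemize}
\item $x\in X'_{(f-f_k)/2}$;
\item $f_k^{(i)}(T^nx)$ is a nilsequence;
\item the Birkhoff averages of $|f_k-f_k^{(i)}|$ at $x$ converge to its integral.
\end{itemize}
This set has full measure. Let $x\in X_f$. Since $X_f$ does not depend on $Y$, the ergodic decomposition lets us assume that $S$ is ergodic. By part (1), we may replace $f$ by $f_k$ and assume that every $g_l$ is $\cZ_k$-measurable.

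Choose approximations $g_l^{(i)}\to g_l$ as in Theorem \ref{structure}. By Theorem \ref{Leib}, the averages formed with $f_k^{(i)}$ and the $g_l^{(i)}$ converge for a.e.\ $y$. Birkhoff's theorem for the maps $S^{a_l}$ then gives
\[ \int\Big(\limsup_N\mathcal A_N(x,y)-\liminf_N\mathcal A_N(x,y)\Big)d\nu(y)\le2\|f_k-f_k^{(i)}\|_1+2\sum_l\|g_l-g_l^{(i)}\|_1. \]
The right side tends to $0$ as $i\to\infty$.
\end{proof}

\section{The Wiener--Wintner Theorem for Multiple Recurrence}\label{sec:WW}

We apply Theorem \ref{main} with $f=1$, first on $Y$ and then on a self-joining of $Y$. We need the orthogonality criterion of Bourgain, Furstenberg, Katznelson and Ornstein \cite{BFKO}, in the form stated in \cite[Theorem 1.2]{ZK}.

\begin{theorem}\label{criterion}
Let $(c_n)$ be a bounded real sequence. Suppose that for every $\delta>0$, the lower density of
\[ \Big\{h\ge1:\ \Big|\frac1N\sum_{n=1}^Nc_nc_{n+h}\Big|<\delta\text{ for all }N_1\le N\le N_2\Big\} \]
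tends to $1$ as $N_1\to\infty$, uniformly in $N_2\ge N_1$. Then $(c_n)$ is a good weight for the pointwise ergodic theorem.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{WW}]
Suppose first that $g_l\in\cZ_k^\perp$. By van der Corput's inequality,
\[ \limsup_N\sup_\theta\Big|\frac1N\sum_{n=1}^Nc_n(y)e^{2\pi in\theta}\Big|^2\ll\frac1H+\frac1H\sum_{h=1}^H\limsup_N\Big|\frac1N\sum_{n=1}^Nc_n(y)c_{n+h}(y)\Big|. \]
By Theorem \ref{main}, the upper limits on the right are limits almost everywhere. By dominated convergence and \eqref{normest}, the integral of the right side is
\[ \ll\frac1H+\frac1H\sum_{h=1}^H\hk{g_l\cdot g_l\circ S^{a_lh}}_k\le\frac1H+\Big(\frac1H\sum_{h=1}^{|a_l|H}\hk{g_l\cdot g_l\circ S^h}_k^{2^k}\Big)^{2^{-k}}. \]
This tends to $0$ because $\hk{g_l}_{k+1}=0$, which proves (1).

Under the same assumption, we verify the hypothesis of Theorem \ref{criterion}. Passing to a topological model, assume that $Y$ is a compact metric space, that $S$ is a homeomorphism, and that $g_1,\dots,g_k$ are continuous. Put $\widetilde S=S^{a_1}\times\dots\times S^{a_k}$. By Theorem \ref{main} and the Stone--Weierstrass theorem, for a.e.\ $y$ the $\widetilde S$-orbit of $(y,\dots,y)$ equidistributes for an $\widetilde S$-invariant measure $\lambda_y$.

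We have $\lambda_{Sy}=(S\times\dots\times S)_*\lambda_y$. So $\lambda=\int\delta_y\otimes\lambda_y\,d\nu(y)$ is invariant under the diagonal action of $S$ on $Y^{k+1}$. Apply Theorem \ref{main} to this system and the functions $(y,\xi)\mapsto g_i(y)g_i(\xi_i)$. It shows that
\[ b_N(y,\xi)=\frac1N\sum_{n=1}^Nc_n(y)\,(g_1\otimes\dots\otimes g_k)(\widetilde S^n\xi) \]
converges $\lambda$-a.e. By (1) and the spectral theorem, $b_N(y,\cdot)\to0$ in $L^2(\lambda_y)$ for a.e.\ $y$. So the limit is $0$.

For a.e.\ $y$, the open set $\{\xi:|b_N(y,\xi)|<\delta\text{ for }N_1\le N\le N_2\}$ therefore has $\lambda_y$-measure tending to $1$ as $N_1\to\infty$, uniformly in $N_2$. The orbit of $(y,\dots,y)$ visits an open set with lower density at least its measure. Also $b_N(y,\widetilde S^h(y,\dots,y))=\frac1N\sum_{n=1}^Nc_n(y)c_{n+h}(y)$. So Theorem \ref{criterion} applies.

By multilinearity, it remains to treat the case when every $g_l$ is $\cZ_k$-measurable. By Theorem \ref{structure} and Birkhoff's theorem, for a.e.\ $y$ there are nilsequences $(c_n')$ for which $\limsup_N\frac1N\sum_{n=1}^N|c_n(y)-c_n'|$ is arbitrarily small. Nilsequences are good weights for the pointwise ergodic theorem \cite{HK09}, and this property passes to such limits. The last assertion of (2) follows by testing the weight on circle rotations.
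\end{proof}

\section*{Appendix}

We prove the lemmas of Section \ref{sec:lemmas}.

\begin{proof}[Proof of Lemma \ref{chain}]
For a dyadic interval $I\subset[M]$, put
\[ \mathfrak m(I)=\frac{\#\{j\in I:\tau(j)=|I|\}}{|I|},\qquad\chi(I)=\sum_{I\subset I'\subset[M]}\mathfrak m(I'), \]
where the sum is over dyadic $I'$. The mean of $\chi(\{j\})$ is $1$. Let $\tau_r(j)$ be the largest power of two $t\in[\tau(j),M]$ with
\[ \lfloor2^r\chi(I_t(j))\rfloor=\lfloor2^r\chi(I_{\tau(j)}(j))\rfloor. \]
This is nonincreasing in $r$. It equals $\tau(j)$ for large $r$, because $\mathfrak m(I_{\tau(j)}(j))>0$.

Each interval $I_{\tau_r(j)}(j)$ is either $[M]$ or has a larger value of $\lfloor2^r\chi\rfloor$ than its parent. So a point $j'$ lies in at most $1+2^r\chi(\{j'\})$ of them. This proves (1), and also property (b) with $\eta=2^{1-r}$.

For (a), let $j\in I$ satisfy $\tau_{r+1}(j)\le|I|\le\tau_r(j)$ and $\tau_{r+1}(j)<\tau_r(j)$. If $\tau(j)=|I|$, then $|I|<\tau_r(j)$, which forces $\mathfrak m(I)<2^{-r}$. So there are at most $2^{-r}|I|$ points of this kind. Otherwise $I'=I_{\tau(j)}(j)$ is a proper subinterval of $I$ with $\chi(I')<\chi(I)+2^{-r}$. Summing over all such $I'$, the number of these points is at most
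\[ \sum_{I'}\mathfrak m(I')|I'|=\sum_{j'\in I}\ \sum_{I'\ni j'}\mathfrak m(I')\le2^{-r}|I|.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{sample}]
Put $n=\lceil\|\sigma\|\rceil+1$ and $\bar\sigma=\sigma/\|\sigma\|$. The probability measure $p_\zeta=|\gamma_\zeta|+(1-\|\gamma_\zeta\|)\bar\sigma$ is at most $n\bar\sigma$. Draw $\xi_1,\dots,\xi_n$ with law $\bar\sigma$ and $u_1,\dots,u_n$ uniformly from $[0,1]$, all independently. Say that $\zeta$ accepts $i$ if $u_i<p_\zeta(\xi_i)/(n\bar\sigma(\xi_i))$.

Each index is accepted with probability $1/n$. So some index is accepted with probability $s=1-(1-1/n)^n\ge1/2$. In that case let $\xi(\zeta)$ be the first accepted point, whose conditional law is $p_\zeta$, and put
\[ b(\zeta)=\frac{\gamma_\zeta(\xi(\zeta))}{2s\,p_\zeta(\xi(\zeta))}. \]
Otherwise put $\xi(\zeta)=\xi_1$ and $b(\zeta)=0$. The required identity follows.
\end{proof}

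\begin{proof}[Proof of Lemma \ref{vN}]
Consider the pairwise independent linear forms $\lambda_0=j$, $\lambda_l=j+a_ln$ for $1\le l\le k$, and $\lambda_{k+1}=n$. Let
\[ F_0(j)=\operatorname{sign}A_t(S^jy),\qquad F_l(j)=g_l(S^jy),\qquad F_{k+1}(n)=t\varphi_t(n)f(T^nx). \]
Up to a bounded factor, $U_t(y)$ is the mean of $\prod_iF_i(\lambda_i(p))$ over the box of points $p=(j,n)$ with $|j|<t$ and $1\le n\le t$.

Fix $i_0\in\{1,\dots,k+1\}$. For each of the $k+1$ indices $i\ne i_0$, choose a nonzero $d_i\in\ZZ^2$ with $\lambda_i(d_i)=0$, and put $b_i=\lambda_{i_0}(d_i)\neq0$. Translating the box by $\sum_ih_id_i$, with $h\in[H]^{k+1}$, changes the mean by $O(H/t)$. After this translation, the function indexed by $i\ne i_0$ does not depend on $h_i$. Average over $h$, and apply the Cauchy--Schwarz inequality once in each $h_i$. This gives
\[ U_t(y)^{2^{k+1}}\ll\EE_{h^0,h^1\in[H]^{k+1}}\,\EE_p\prod_{\epsilon\in\{0,1\}^{k+1}}F_{i_0}\Big(\lambda_{i_0}(p)+\sum_ib_ih_i^{\epsilon_i}\Big)+O(H/t). \]

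Let $t\to\infty$. If $i_0=l\le k$, then for each $n$ the mean in $j$ is taken over an interval of length $2t-1$ within distance $O(t)$ of the origin. By genericity, $\EE_p$ tends to $\int\prod_\epsilon g_l\circ S^{\sum_ib_ih_i^{\epsilon_i}}\,d\nu$. If $i_0=k+1$, it tends to the corresponding integral for $f$, multiplied by $\int\varphi^{2^{k+1}}$. Finally let $H\to\infty$, and apply \eqref{box} to the cubes $[H]^{k+1}-h^0$. That bound is uniform in $h^0$, since it holds along every sequence of cubes with growing side.
\end{proof}

\noindent\textbf{Remark:} By truncation, H\"older's inequality and Birkhoff's theorem, Theorem \ref{main}(2) extends to $f\in L^{p_0}(\mu)$ and $g_l\in L^{p_l}(\nu)$ with $\sum_{l=0}^k1/p_l\le1$. Our argument does not cover the case in which the weight is itself a multiple recurrence sequence and the second system also carries two or more functions. For that case, see the norm convergence theorem of \cite{AM}.

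\end{document}
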